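\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Non-smooth curves and Dirichlet's theorem]{Equidistribution of expanding translates of non-smooth curves and Dirichlet's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

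\begin{abstract}
We prove that the expanding translates of a curve in $\R^k$ equidistribute in $\SL(k+1,\R)/\Gamma$ if the curve is $(C,\alpha)$-good, lies in no affine hyperplane, and has a nonzero derivative almost everywhere. No further smoothness is needed. Hence Dirichlet's theorem cannot be improved at almost every point of such a curve. For curves with a H\"older derivative we obtain the latter conclusion with extremality and nonplanarity in place of goodness. Examples show that neither goodness nor the condition on the derivative can be dropped.
\end{abstract}

\maketitle

\section{Introduction}

Fix $k\ge2$ and put $n=k+1$. For $\xi\in\R^k$, $N\in\N$ and $0<\delta\le1$, consider the following systems in integers:
\begin{itemize}
\item[(A)] $|q_1\xi_1+\dots+q_k\xi_k-p|\le\delta N^{-k}$ and $0<\max_j|q_j|\le\delta N$;
\item[(B)] $\max_j|q\xi_j-p_j|\le\delta N^{-1}$ and $0<|q|\le\delta N^k$.
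\end{itemize}
By Dirichlet's theorem both are soluble when $\delta=1$. Let $\cN\subset\N$ be infinite. We say that Dirichlet's theorem \emph{cannot be improved for $\xi$ along $\cN$} if, for every $\delta<1$, there are infinitely many $N\in\cN$ for which neither system is soluble.

Davenport and Schmidt \cite{DS} began the study of this property on curves. Kleinbock and Weiss \cite{KW} ruled out improvement by small $\delta$ for a large class of curves, defined without reference to derivatives. Let $B\subset\R^d$ be a ball and $\phi:B\to\R^k$ a bounded continuous map. Following \cite{KM}, call $\phi$ \emph{good} if there are $C,\alpha>0$ such that
\begin{equation}\label{eq:good}
\bigl|\{s\in J:|\ell(\phi(s))|<\eps\sup\nolimits_J|\ell\circ\phi|\}\bigr|\le C\eps^\alpha|J|
\end{equation}
for all affine functions $\ell$, all balls $J\subset B$ and all $\eps>0$. Call $\phi$ \emph{nonplanar} if the preimage of every affine hyperplane is null. A good map is nonplanar as soon as its image lies in no hyperplane. The theorem of \cite{KW} applies to all good nonplanar maps.

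The full range $\delta<1$ has required smoothness. Shah \cite{Shah} reached it for nonplanar analytic curves. Shi and Weiss \cite{SW} treated nondegenerate $C^2$ curves in the plane, for $\cN=\N$. Shah and Yang \cite{SY1} treated curves which are $k+1$ times differentiable and whose first $k$ derivatives are independent. We show that one derivative, almost everywhere, is enough.

Recall that $\xi$ is \emph{very well approximable} (VWA) if $|p+q\cdot\xi|\le|q|^{-k-\eps}$ has infinitely many integer solutions for some $\eps>0$. A curve is \emph{extremal} if almost none of its points is VWA.

\begin{theorem}\label{thm:Dir}
Let $\phi:[a,b]\to\R^k$ be a nonplanar curve with a nonzero derivative at almost every point.
\begin{enumerate}
\item If $\phi$ is good and $\cN\subset\N$ is infinite, then for almost every $s$ Dirichlet's theorem cannot be improved for $\phi(s)$ along $\cN$.
\item If $\phi$ is extremal and of class $C^{1,\beta}$ for some $\beta>0$, the same holds for $\cN=\N$.
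\end{enumerate}
\end{theorem}

The condition on the derivative holds for every rectifiable curve parametrized by arc length.

\subsubsection*{Notation}
Let $G=\SL(n,\R)$, let $\Gamma$ be a lattice in $G$, and let $\mu_G$ be the invariant probability measure on $G/\Gamma$. Let $e_0,\dots,e_k$ be the standard basis of $\R^n$, and identify $\R^k$ with the span of $e_1,\dots,e_k$. Put
\[
a_t=\diag(e^{kt},e^{-t},\dots,e^{-t}),\qquad X_\xi=\begin{pmatrix}0&\xi\\0&0\end{pmatrix},\qquad u(\xi)=I+X_\xi,
\]
and $U=u(\R^k)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\phi:[a,b]\to\R^k$ be a good nonplanar curve with a nonzero derivative at almost every point. Then for every lattice $\Gamma$, every $x\in G/\Gamma$ and every bounded continuous function $f$,
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\frac1{b-a}\int_a^bf(a_tu(\phi(s))x)\,ds=\int f\,d\mu_G.
\end{equation}
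\end{theorem}

Shah \cite[Question~6.1]{ShahQ} raised the equidistribution problem for analytic curves and also for $(C,\alpha)$-good curves. The analytic case is \cite[Theorem~1.2]{Shah}. Theorem~\ref{thm:main} applies, for example, to
\begin{equation}\label{eq:W}
\phi_1(s)=s,\qquad \phi_j(s)=\sum_{\substack{m\ge1\\ m\equiv j\ (\mathrm{mod}\ k-1)}}2^{-(1+\beta)m}\cos(2^ms)\quad(2\le j\le k)
\end{equation}
on $[0,1]$, where $0<\beta<1$. Here no $\phi_j$ with $j\ge2$ agrees with a $C^2$ function on a set of positive measure; see \S\ref{sec:ex}.

The second part of Theorem~\ref{thm:Dir} comes from a result which assumes neither goodness nor any curvature.

\begin{theorem}\label{thm:dense}
Let $\Gamma=\SL(n,\Z)$ and $\beta>0$. Almost every point $\xi$ of a $C^{1,\beta}$ submanifold of $\R^k$ of positive dimension has one of the following properties:
\begin{enumerate}
\item $\xi$ is VWA;
\item for some divisor $l\ge2$ of $n$, $\xi$ lies in an affine subspace of dimension $n/l-1$ defined over a real number field of degree $l$;
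\item $a_tu(\xi)\Gamma$ visits every nonempty open set at arbitrarily large times.
\end{enumerate}
\end{theorem}

If $n$ is prime, only countably many points satisfy (2). The subspaces in (2) are known obstructions \cite{SW,SY3}. Under Diophantine conditions on the affine span, stronger conclusions than density are known for analytic manifolds \cite{SY3} and for affine subspaces \cite{SY4}. See also \cite{SoW} for nonplanar analytic curves.

One might hope that nonplanarity alone suffices for rectifiable curves, or that Theorem~\ref{thm:main} holds for all good nonplanar curves. Both statements are false.

\begin{theorem}\label{thm:sharp}
Let $\Gamma=\SL(n,\Z)$ and let $x$ be the identity coset.
\begin{enumerate}
\item There is a nonplanar $C^\infty$ curve on $[0,1]$, with nowhere vanishing derivative, for which \eqref{eq:main} fails. If $k\ge3$, then $\phi(s)$ is moreover singular (that is, $a_tu(\phi(s))x\to\infty$) on a set of measure $1/2$.
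\item There is a good nonplanar curve, differentiable almost everywhere, for which \eqref{eq:main} fails.
\end{enumerate}
\end{theorem}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}
As in \cite{Shah}, limit measures are invariant under unipotent elements tangent to the curve. By Ratner's theorem, we must show that they do not charge the singular sets. The usual linearization needs \eqref{eq:good} for polynomials in $\phi$. This can fail even for smooth nondegenerate curves, which is why \cite{SY1,SY2} use Taylor expansions of high order.

We use affine functions only. The non-divergence theorem of \cite{KM} shows that \emph{all $G$-translates} of a limit measure form a tight family. We may therefore translate a hypothetical singular part until its linearizing vectors are nearly fixed by a copy of $\SL(2,\R)$ containing the tangent direction. Near such a vector the displacement along the curve is governed by an affine function of $\phi$ (Proposition~\ref{prop:basic}). Then \eqref{eq:good} applies, and a covering argument finishes the proof.

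The papers \cite{Shah,SY1,SY2} also allow $G$ to act on a homogeneous space of a larger group. We do not obtain that extension for good curves.

\subsection{A variation of the equidistribution result}
The proof allows several parameters, weights and moving base points. For smooth curves with weights, compare \cite{SY2}.

\begin{theorem}\label{thm:gen}
Let $B\subset\R^d$ be an open ball, and let $\phi:B\to\R^k$ be good, nonplanar and differentiable almost everywhere. Let
\[
A_i=\diag(e^{t_{i,1}+\dots+t_{i,k}},e^{-t_{i,1}},\dots,e^{-t_{i,k}}),\qquad \min_jt_{i,j}\to\infty .
\]
Assume either that the differences $t_{i,j}-t_{i,j'}$ are bounded and $d\phi\ne0$ almost everywhere, or that $d\phi_j\neq0$ almost everywhere for each $j$. Let $(x_i)$ be a relatively compact sequence in $G/\Gamma$. Then for all $\chi\in L^1(B)$ and all bounded continuous $f$,
\[
\lim_{i\to\infty}\int_B\chi(s)f(A_iu(\phi(s))x_i)\,ds=\int_B\chi\,ds\int f\,d\mu_G .
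\]
\end{theorem}

Theorem~\ref{thm:main} is a special case. We prove Theorem~\ref{thm:gen} in \S\S\ref{sec:nondiv}--\ref{sec:Ratner}, Theorem~\ref{thm:dense} in \S\ref{sec:dense}, and Theorem~\ref{thm:sharp} in \S\ref{sec:ex}.

\section{Deduction of Theorem~\ref{thm:Dir} from Theorems~\ref{thm:dense} and~\ref{thm:gen}}

We use Dani's correspondence as in \cite{KW,Shah}. For $\delta<1$, let $\Omega_\delta$ be the set of unimodular lattices $\Delta$ such that neither $\Delta$ nor its dual has a nonzero point in $[-\delta,\delta]^n$. This set is open and contains $\Z^n$. For $t=\log N$, the lattice $a_tu(\xi)\Z^n$ and its dual consist of the vectors
\[
(N^k(p+q\cdot\xi),N^{-1}q)\qquad\text{and}\qquad(N^{-k}q,N(p-q\xi))
\]
respectively. So if $a_tu(\xi)\Z^n\in\Omega_\delta$, then (A) and (B) are both insoluble.

In case (1), fix $N_0$, and let $E$ be the set of $s$ such that $a_{\log N}u(\phi(s))\Z^n\notin\Omega_\delta$ for all $N\in\cN$ with $N\ge N_0$. Apply Theorem~\ref{thm:gen} with $\chi=1_E$ and a nonzero $f\ge0$ supported in $\Omega_\delta$. It gives $|E|=0$. Now take the union over $N_0$ and over rational $\delta$.

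In case (2), apply Theorem~\ref{thm:dense} to arcs on which $\phi'\ne0$. The first alternative is null by extremality. The second involves countably many proper affine subspaces, so it is null by nonplanarity. The third gives arbitrarily late visits to a fixed compact subset of $\Omega_\delta$. Since $\log(N+1)-\log N\to0$, there are infinitely many visits to $\Omega_\delta$ at times $\log N$. \qed

\section{Non-divergence of all translates of the limiting distributions}\label{sec:nondiv}

In this section and in \S\ref{sec:Ratner} we assume the hypotheses of Theorem~\ref{thm:gen}. We may pass to subsequences freely. Write $x_i=g_i\Gamma$ with $(g_i)$ bounded, and put
\[
h_i(s)=A_iu(\phi(s))g_i .
\]
We have $A_iX_\xi A_i^{-1}=X_{D_i\xi}$, where $D_i$ is diagonal and all its diagonal entries tend to infinity. We may assume that $D_i/\|D_i\|\to D$. Under either hypothesis of the theorem,
\[
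T(s):=D\,d\phi(s)(\R^d)\neq0\quad\text{for almost every }s.
\]

Call a function $(C,\alpha)$-good if it satisfies \eqref{eq:good} in place of $\ell\circ\phi$. If $F$ is an affine map from $\R^k$ to a normed space, then $\|F\circ\phi\|$ is $(C,\alpha)$-good: compose with a functional which norms $F\circ\phi$ at a point where the supremum is nearly attained. A product of $m$ such functions is $(mC,\alpha/m)$-good.

\begin{lemma}\label{lem:exp}
Let $0<r<n$, $g\in G$, and let $J\subset B$ be a ball. Then $\sup_{s\in J}\|gh_i(s)\omega\|\to\infty$, uniformly over unit vectors $\omega\in\bigwedge^r\R^n$.
\end{lemma}

\begin{proof}
We may ignore $g$ and $g_i$. Write $\omega=e_0\wedge\omega_1+\omega_2$ with $\omega_1,\omega_2\in\bigwedge\R^k$. Then
\[
u(\xi)\omega=e_0\wedge(\omega_1+\iota_\xi\omega_2)+\omega_2,
\]
where $\iota_\xi$ is contraction. The affine map $\xi\mapsto\omega_1+\iota_\xi\omega_2$ is nonzero. By nonplanarity and compactness, the supremum of its norm on $\phi(J)$ is bounded below uniformly in $\omega$. Finally, $A_i$ expands $e_0\wedge\bigwedge^{r-1}\R^k$ by at least $\exp(\min_jt_{i,j})$.
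\end{proof}

We use the following form of \cite[Theorem~4.1]{KM}. Let $\mathcal S$ be a partially ordered set whose chains have at most $m$ elements. For $W\in\mathcal S$, let $\psi_W\ge0$ be continuous and $(C,\alpha)$-good on the dilated ball $3^mJ$, with $\sup_J\psi_W\ge\rho$. Suppose that at each point only finitely many $\psi_W$ are below $\rho$. Let $0<\eps\le\rho$. Then for every $s\in J$ outside a set of measure $O_{m,d,C}((\eps/\rho)^\alpha|J|)$ there is a chain in $\mathcal S$ such that
\begin{itemize}
\item $\eps\le\psi_W(s)\le\rho$ for every $W$ in the chain;
\item $\psi_W(s)\ge\rho$ for every other $W$ comparable with all its members.
\end{itemize}

\begin{proposition}\label{prop:tight}
There is $m\ge0$, and for every $\eta>0$ a compact set $\cK_\eta\subset G/\Gamma$, such that for every $g\in G$ and every ball $J$ with $3^mJ\subset B$,
\[
|\{s\in J:gh_i(s)\Gamma\notin\cK_\eta\}|\le\eta|J|\quad\text{for all large }i.
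\]
\end{proposition}

The point is that $\cK_\eta$ does not depend on $g$ or $J$.

\begin{proof}
We may assume that $G/\Gamma$ is not compact. As $n\ge3$, Margulis' arithmeticity theorem gives a $\Q$-structure on $G$ for which $\Gamma$ is commensurable with the integer points \cite[\S\S5.2--5.3]{Morris}. The standard representation is then defined over a number field. Restriction of scalars gives a rational representation $E$ whose irreducible constituents over $\mathbb C$ have dimension $n$. Thus
\[
E\cong(\R^n)^{m'}\oplus(\R^{n*})^{m''},
\]
and a subgroup $\Gamma'$ of finite index in $\Gamma$ preserves a lattice $E_\Z$. The map from $G/\Gamma'$ to the space of lattices in $E$ is proper. By Mahler's criterion, it is enough to bound the nonzero vectors of $gh_i(s)E_\Z$ from below.

The commutant $\mathcal C$ of $G$ in $\mathrm{End}(E)$ is spanned by finitely many elements $c_\iota$ preserving $E_\Z$. Let $\mathcal S$ be the set of nonzero rational $\mathcal C$-invariant subspaces, and let $m=\dim E$. Let $\psi_W(s)$ be the covolume of $gh_i(s)(W\cap E_\Z)$. Choose $0<\rho\le1$ below the covolumes of all nonzero subgroups of $E_\Z$.

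Since $\mathcal C=\mathrm M_{m'}(\R)\times\mathrm M_{m''}(\R)$, each $W\in\mathcal S$ has the form $(W')^{m'}\oplus(W'')^{m''}$. Hence
\[
\psi_W(s)=\mathrm{covol}(W\cap E_\Z)\,\|gh_i(s)\omega'\|^{m'}\|gh_i(s)\omega''\|^{m''},
\]
where $\omega'$ and $\omega''$ are unit multivectors representing $W'$ and the annihilator of $W''$. So $\psi_W$ is good, with constants independent of $W$, $g$ and $i$. A multivector of degree $0$ or $n$ contributes the factor $1$. By Lemma~\ref{lem:exp} and goodness, for large $i$ each factor is at least $1$ on more than half of $J$. Therefore $\sup_J\psi_W\ge\rho$ for all $W$.

Suppose $s$ has a chain $W_1\subset\dots\subset W_l$ as above. Put $W_0=0$ and $W_{l+1}=E$. Given $0\ne w\in E_\Z$, choose $j$ with $w\in W_{j+1}\smallsetminus W_j$. The space $W=W_j+\mathcal Cw$ lies in $\mathcal S$ and is comparable with the chain. Modulo $W_j$ it has a basis of $p\ge1$ vectors $c_\iota w$. Since the $c_\iota$ commute with $G$, and $W_j$ has covolume at most $1$ at $s$,
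\[
\eps\le\psi_W(s)\le\bigl(\max_\iota\|c_\iota\|\cdot\|gh_i(s)w\|\bigr)^p.
\]
So $\|gh_i(s)w\|\ge\eps/\max_\iota\|c_\iota\|$. Now take $\eps$ small in terms of $\eta$.
\end{proof}

After passing to a subsequence, there is a measurable family of measures $\mu_s$ of mass at most one such that
\[
f(h_i(s)\Gamma)\longrightarrow\mu_s(f)\quad\text{weak-$*$ in }L^\infty(B),\qquad f\in C_0(G/\Gamma).
\]
To obtain it, disintegrate a limit of the images of Lebesgue measure under $s\mapsto(s,h_i(s)\Gamma)$. Theorem~\ref{thm:gen} follows once we show that $\mu_s=\mu_G$ for almost every $s$. The next lemma is a measurable version of \cite[Theorem~3.1]{ShahQ}.

\begin{lemma}\label{lem:inv}
For almost every $s$, the measure $\mu_s$ is invariant under $u(T(s))$.
\end{lemma}

\begin{proof}
Fix $w\in\Q^d$, and put $w_i=w/\|D_i\|$ and $\xi(s)=D\,d\phi(s)w$. For almost every $s$,
\[
h_i(s+w_i)h_i(s)^{-1}=u\bigl(D_i(\phi(s+w_i)-\phi(s))\bigr)\longrightarrow u(\xi(s)).
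\]
Let $\chi\in C_c(B)$ and $f\in C_c(G/\Gamma)$. A change of variable, uniform continuity and dominated convergence give
\[
\int\chi(s)\bigl[f(u(\xi(s))h_i(s)\Gamma)-f(h_i(s)\Gamma)\bigr]\,ds\longrightarrow0.
\]
Approximating $\xi$ by simple functions, we see that the limit also equals $\int\chi(s)[\mu_s(f\circ u(\xi(s)))-\mu_s(f)]\,ds$. Let $w$, $\chi$ and $f$ run over countable dense sets.
\end{proof}

From now on fix a point $s_0$ with the following properties, which hold almost everywhere. It is a Lebesgue point of $s\mapsto\mu_s(f)$ for every $f\in C_0(G/\Gamma)$. The derivative $d\phi$ exists and is approximately continuous at $s_0$. The space $T:=T(s_0)$ is nonzero, and $\mu:=\mu_{s_0}$ is $u(T)$-invariant.

Letting $J$ shrink to $s_0$ in Proposition~\ref{prop:tight}, we get
\begin{equation}\label{eq:tight}
(g\mu)(\cK_\eta)\ge1-\eta\qquad\text{for all }g\in G,\ \eta>0.
\end{equation}
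So the weak-$*$ closure $\mathcal M$ of $G\mu$ is a compact $G$-invariant set of probability measures.

\section{Linear dynamics near vectors fixed by $\SL(2,\R)$}\label{sec:basic}

For a nonzero subspace $T\subset\R^k$, let $S_T=\SL(\R e_0\oplus T)$, acting trivially on the orthogonal complement. It contains $u(T)$. Let $V$ be a finite dimensional $G$-module, and write $V^F$ for the space of vectors fixed by a subgroup $F$. Let $V_1$ be the $S_T$-invariant complement of $V^{S_T}$, and let $\pr:V\to V_1$ be the projection.

\begin{proposition}\label{prop:basic}
Let $v_0\in V^{S_T}$. There are a neighbourhood $O$ of $e$ in $G$ and $\kappa>0$ with the following property. If $v\in Ov_0$ and $\xi\in\R^k$ satisfy $\dist(\xi,T)\le\kappa|\xi|$ and $\|X_\xi v\|\le\kappa$, then
\[
\|u(\xi)v-v\|\le2\|X_\xi v\|\le4\|\pr(u(\xi)v-v)\|.
\]
\end{proposition}

Note that $\xi$ may be arbitrarily long. The use of an invariant complement in the proof goes back to Richardson \cite{Ri}.

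\begin{proof}
Let $v_j=g_jv_0$ with $g_j\to e$. Let $\xi_j=r_j\theta_j$, where $r_j>0$ and the unit vectors $\theta_j$ converge to some $\theta\in T$. Suppose that $w_j:=X_{\xi_j}v_j\to0$. It is enough to prove that
\begin{equation}\label{eq:lin}
u(\xi_j)v_j-v_j=w_j+o(\|w_j\|),\qquad\pr w_j=w_j+o(\|w_j\|).
\end{equation}

Put $X=X_\theta$ and $\mathfrak s=\mathfrak{sl}(\R e_0\oplus\R\theta)$. Let $H_0\in\mathfrak s$ act by $1$ on $e_0$ and by $-1$ on $\theta$. The Lie algebra $\mathfrak f$ of the stabilizer $F$ of $v_0$ contains $\mathfrak s$. Choose an $\mathfrak s$-invariant complement $\fm$ to $\mathfrak f$ in $\mathfrak{sl}(n,\R)$.

The eigenvalues of $\mathrm{ad}\,H_0$ are $0,\pm1,\pm2$, and the eigenspaces for $\pm2$ lie in $\mathfrak s$. Hence $\fm=\fm_{-1}\oplus\fm_0\oplus\fm_1$. The map $\mathrm{ad}\,X$ kills $\fm_0\oplus\fm_1$ and sends $\fm_{-1}$ isomorphically onto $\fm_1$.

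Choose rotations $k_j\to e$ with $X_{\theta_j}=\Ad(k_j)X$. By the inverse function theorem,
\[
g_j^{-1}k_j=f_j\exp(\zeta_j)\exp(\zeta_j'),\qquad f_j\in F,\quad\zeta_j\in\fm_{-1},\quad\zeta_j'\in\fm_0\oplus\fm_1,
\]
with $f_j\to e$ and $\zeta_j\to0$. Thus $Y_j:=\Ad(g_j^{-1})X_{\theta_j}=\Ad(f_j\exp\zeta_j)X$. Since $Xv_0=0$ and $(\mathrm{ad}\,X)^2\zeta_j=0$, we have for all $r\in\R$
\[
\exp(rY_j)v_0=f_j\exp(\zeta_j)\exp(-\zeta_j-r[X,\zeta_j])v_0 .
\]
If $\zeta_j=0$, all terms in \eqref{eq:lin} vanish. Otherwise the left side is a polynomial in $r$ of bounded degree, and the right side is uniformly bounded for $|r|\le1/\|\zeta_j\|$. Hence
\[
\|Y_j^lv_0\|\ll\|\zeta_j\|^l\qquad(l\ge1).
\]
On the other hand,
\[
w_j=r_jg_jY_jv_0=r_j\bigl([\zeta_j,X]v_0+o(\|\zeta_j\|)\bigr).
\]
The linear map $\zeta\mapsto[\zeta,X]v_0$ is injective on $\fm_{-1}$, so $\|w_j\|\asymp r_j\|\zeta_j\|$. The vector $[\zeta_j,X]v_0$ has $H_0$-eigenvalue $1$, so it lies in $V_1$. This gives the second half of \eqref{eq:lin}. The first half follows from
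\[
u(\xi_j)v_j-v_j-w_j=\sum_{l\ge2}\frac{r_j^l}{l!}g_jY_j^lv_0=O(\|w_j\|^2).\qedhere
\]
\end{proof}

\section{Ratner's theorem and avoidance of singular sets}\label{sec:Ratner}

\subsection{Singular sets}\label{ss:sing}
Let $\pi:G\to G/\Gamma$ be the quotient map. Let $\mathcal H$ be the set of closed connected subgroups $H$ such that $H\cap\Gamma$ is a lattice in $H$ and some unipotent one-parameter subgroup of $H$ is ergodic on $H/H\cap\Gamma$. For a nontrivial connected unipotent group $W$, put
\[
N(H,W)=\{g:g^{-1}Wg\subset H\},\qquad S(H,W)=\bigcup_{H'\in\mathcal H,\ H'\subsetneq H}N(H',W).
\]
Ratner's theorem \cite{Ra}, in the form of \cite[Theorem~2.2]{MS}, gives the following. If $\nu\ne\mu_G$ is a $W$-invariant probability measure, then there is $H\in\mathcal H$ with $H\ne G$ and
\begin{equation}\label{eq:Ratner}
\nu(\pi(N(H,W)))>0=\nu(\pi(S(H,W))).
\end{equation}

Let $V=\bigwedge^{\dim H}\mathfrak{sl}(n,\R)$, and let $p_H\in V$ be a nonzero vector representing the Lie algebra of $H$. The orbit $\Gamma p_H$ is closed and discrete \cite[Theorem~3.4]{DM}. For $\cD\subset V$ put
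\[
Z(\cD)=\pi(\{g:gp_H\in\cD\}).
\]
Then $gZ(\cD)=Z(g\cD)$ and $\pi(N(H,W))\subset Z(V^W)$. By discreteness, $Z(\cD)$ is closed when $\cD$ is compact, and $Z$ commutes with decreasing intersections of compact sets. Since $G$ is simple, $Z(V^G)=\emptyset$.

\subsection{Translating the singular part}
Suppose from now on that $\mu\ne\mu_G$. Choose $H$ as above for $\nu=\mu$ and $W=u(T)$.

For a nonzero subspace $T'\subset\R^k$, let $b_\tau^{T'}\in S_{T'}$ act by $e^{-\tau\dim T'}$ on $e_0$ and by $e^\tau$ on $T'$.

\begin{lemma}\label{lem:push}
Let $\lambda\in\mathcal M$ satisfy $\lambda(Z(V^{u(T')}))>0$. Then every limit point $\lambda'$ of $b^{T'}_\tau\lambda$, as $\tau\to\infty$, satisfies $\lambda'(Z(V^{S_{T'}}))>0$.
\end{lemma}

\begin{proof}
Choose a compact set $\cD\subset V^{u(T')}$ with $\lambda(Z(\cD))>0$. In a nontrivial irreducible $S_{T'}$-module, the vectors fixed by $u(T')$ form the eigenspace of $b_\tau^{T'}$ containing the highest weight vector. This eigenspace is contracted as $\tau\to\infty$.

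So there is a compact set $\cD_0\subset V^{S_{T'}}$ whose closed $\eps$-neighbourhood $\cD_\eps$ contains $b_\tau^{T'}\cD$ for all large $\tau$. No mass escapes, by \eqref{eq:tight}, and $Z(\cD_\eps)$ is closed. Hence $\lambda'(Z(\cD_\eps))\ge\lambda(Z(\cD))$. Let $\eps\to0$.
\end{proof}

Taking $T'=\R^k$ shows that every member of $\mathcal M$ vanishes on $Z(V^U)$. Now let $\lambda$ be a limit point of $b_\tau^T\mu$. By the lemma, $\lambda(\pi(Y))>0$, where
\[
Y=\{g:gp_H\in V^{S_T}\smallsetminus V^U\}.
\]
By second countability there is $g_*\in Y$ such that $\lambda(\pi(Y\cap Og_*))>0$ for every neighbourhood $O$ of $e$.

Apply Proposition~\ref{prop:basic} to $v_0=g_*p_H$ to get $O$ and $\kappa$. We may take $O$ open and relatively compact, with $\overline Ov_0\cap V^U=\emptyset$. Fix $\eta$ with $0<\eta<\lambda(\pi(Y\cap Og_*))$, and put
\[
\cU_\eps=\{v\in Ov_0:\|\pr v\|<\eps\}.
\]
The set $Z(\cU_\eps)$ is open and contains $\pi(Y\cap Og_*)$. So for every $\eps>0$ there is $b=b_\tau^T$ with
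\begin{equation}\label{eq:conc}
(b\mu)(Z(\cU_\eps))>\eta.
\end{equation}
We show that this is impossible for small $\eps$.

\subsection{Proof of Theorem~\ref{thm:gen}}
We first fix constants which do not depend on $\eps$. Let $R=2\kappa+\sup_{v\in Ov_0}\|v\|$. Let $\cK=\cK_{\eta'}$, where $\eta'$ is small in terms of $\eta$ and $d$. By discreteness there is $N_0$ such that
\begin{equation}\label{eq:mult}
\#\{p\in\Gamma p_H:\|gp\|\le R\}\le N_0\qquad\text{whenever }g\Gamma\in\cK.
\end{equation}

Let $0<\eps<1/4$ and take $b$ as in \eqref{eq:conc}. We have $bX_\xi b^{-1}=X_{D_b\xi}$ for an invertible linear map $D_b$ preserving $T$. Hence
\[
bh_i(s')=u(\xi_i(s,s'))\,bh_i(s),\qquad\xi_i(s,s')=D_bD_i(\phi(s')-\phi(s)).
\]
The linear map $\Lambda=D_bD\,d\phi(s_0)$ has image $T\ne0$. Choose $\sigma>0$ so that the cone $\Sigma=\{w:|\Lambda w|\ge\sigma|w|\}$ misses at most a proportion $\eps$ of the unit ball of $\R^d$. If
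\begin{equation}\label{eq:diff}
|\phi(s')-\phi(s)-d\phi(s_0)(s'-s)|\le\delta|s'-s|,
\end{equation}
then $\xi_i(s,s')/\|D_i\|$ differs from $\Lambda(s'-s)$ by at most $(O(\delta)+o(1))|s'-s|$. Fix $\delta$ so small that, for large $i$, the conditions \eqref{eq:diff} and $s'-s\in\Sigma$ imply
\[
\dist(\xi_i(s,s'),T)\le\kappa|\xi_i(s,s')|.
\]

Choose a small ball $J$ centred at $s_0$, and then a small $r_0>0$ less than its radius. We may arrange that the following hold for all large $i$.
\begin{enumerate}
\item[(i)] The set of $s\in J$ with $bh_i(s)\Gamma\in Z(\cU_\eps)$ has measure greater than $\eta|J|$.
\item[(ii)] For $s\in J$ outside a set of measure $\eta|J|/4$, the inequality \eqref{eq:diff} holds whenever $|s'-s|\le r_0$.
\item[(iii)] For $s\in J$ outside a set of measure $\eta|J|/4$, and every $r\le r_0$, we have $bh_i(s')\Gamma\in\cK$ for at least three quarters of the points $s'\in B(s,r)$.
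\end{enumerate}
Indeed, (i) follows from \eqref{eq:conc}, because $s_0$ is a Lebesgue point. For (ii), the set where $\|d\phi(s)-d\phi(s_0)\|<\delta$ has density one at $s_0$, and each of its points satisfies \eqref{eq:diff} for all $s'$ close enough to $s$. For (iii), apply Proposition~\ref{prop:tight} to $g=b$ and the ball $2J$, and use the Hardy--Littlewood maximal inequality. This step determines $\eta'$.

Fix a large $i$. For $p\in\Gamma p_H$, let $E_p$ be the set of $s\in J$ which are not exceptional in (ii) or (iii) and satisfy $bh_i(s)p\in\cU_\eps$. Put
\[
F_p=\{s\in2J:bh_i(s)\Gamma\in\cK,\ \|bh_i(s)p\|\le R\}.
\]
By (i)--(iii) and \eqref{eq:mult},
\begin{equation}\label{eq:sums}
\sum_p|E_p|\ge\eta|J|/2,\qquad\sum_p|F_p|\le2^dN_0|J|.
\end{equation}

Let $s\in E_p$, and put $v=bh_i(s)p$ and $\psi(s')=\|X_{\xi_i(s,s')}v\|$. The function $\psi$ is the norm of an affine function of $\phi(s')$, so it is $(C,\alpha)$-good. It vanishes at $s$.

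Since $\overline Ov_0$ is compact and misses $V^U$, the norm of the linear map $y\mapsto X_{D_bD_iy}v$ tends to infinity with $i$, uniformly in $v$. By nonplanarity and compactness, $\sup_{s'\in B(s,r_0)}|\ell(\phi(s')-\phi(s))|$ is bounded below over $s\in J$ and unit functionals $\ell$. So, if $i$ was chosen large enough, every such $s$ is the centre of a ball $Q$ of radius at most $r_0$ with $\sup_Q\psi=\kappa$.

Proposition~\ref{prop:basic} applies to $v$ and $\xi_i(s,s')$ for every $s'\in Q\cap(s+\Sigma)$. Its first inequality gives $\|bh_i(s')p\|\le R$. Together with (iii), this yields
\[
|Q\cap F_p|\ge|Q|/2.
\]
If also $s'\in E_p$, its second inequality gives $\psi(s')<4\eps$. Hence
\[
|Q\cap E_p|\le\eps'|Q|,\qquad\eps'=\eps+C(4\eps/\kappa)^\alpha.
\]
By the Besicovitch covering theorem, $|E_p|\ll_d\eps'|F_p|$. Now \eqref{eq:sums} gives $\eta\ll_d\eps'N_0$. Since $\eta$, $\kappa$ and $N_0$ do not depend on $\eps$, this is false for small $\eps$.

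Therefore $\mu_s=\mu_G$ for almost every $s$. This proves the theorem for $f\in C_0(G/\Gamma)$. As no mass escapes, it holds for all bounded continuous $f$. \qed

\section{Dense trajectories on curves with a H\"older derivative}\label{sec:dense}

We now prove Theorem~\ref{thm:dense}, so $\Gamma=\SL(n,\Z)$. We may assume $\beta\le1$. By Fubini's theorem it suffices to treat a $C^{1,\beta}$ curve $\phi$, parametrized by arc length on a compact interval. Put $h_t=h_t(s)=a_tu(\phi(s))$ and $\theta=\phi'(s)$. Let $e_0^*=(1,0)$ and $\theta^*=(0,\theta)$, viewed as row vectors. Since $n\ge3$,
\begin{equation}\label{eq:straight}
h_t(s+re^{-nt})=u\bigl(r\theta+O(e^{-\beta t})\bigr)h_t(s)\qquad(|r|\le e^{\beta t}).
\end{equation}

If $\phi(s)$ is not VWA, the shortest nonzero vector of $h_t\Z^n$ has length at least $e^{-o(t)}$. By Minkowski's second theorem, $h_t\Z^n$ then has a basis of vectors of length $e^{o(t)}$, and
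\begin{equation}\label{eq:notVWA}
\|h_t\omega\|\ge e^{-o(t)}\quad\text{uniformly over }0\ne\omega\in\textstyle\bigwedge^r\Z^n.
\end{equation}

\subsection{Three kinds of obstruction}
By an \emph{obstruction} we mean one of the following:
\begin{enumerate}
\item[(I)] a nonzero decomposable element of $\bigwedge^r\Z^n$, with $0<r<n$;
\item[(II)] an integer skew-symmetric matrix $\omega$ with $\det\omega\neq0$, on which $g\in G$ acts by $\omega\mapsto g\omega g^{\mathsf T}$;
\item[(III)] a non-scalar integer matrix, on which $G$ acts by conjugation.
\end{enumerate}
These correspond to the three cases found for analytic manifolds in \cite{SY3}.

\begin{proposition}\label{prop:obs}
Let $0\ne f\in C_c(G/\Gamma)$ be nonnegative, let $g_i\in G$, and let $N_i\to\infty$. Suppose that the average of $f(u(r\theta)g_i\Gamma)$ over $|r|\le N_i$ tends to $0$. Then along a subsequence there are obstructions $\omega_i$ such that $\sup_{|r|\le N_i}\|u(r\theta)g_i\omega_i\|$ is bounded.
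\end{proposition}

\begin{proof}
We may assume that this supremum is at least $1$ for all obstructions of type (I). By \cite[Theorem~5.2]{KM}, the uniform measures on the orbit segments are then tight. Pass to a limit $\nu$. It is invariant under $W=u(\R\theta)$, and $\nu(f)=0$. So \eqref{eq:Ratner} holds for some $H\ne G$.

We use the linearization theorem of \cite{DM,MS}; see also \cite[\S5]{Shah}. Given $\eps>0$ and a compact subset of $\pi(N(H,W))\smallsetminus\pi(S(H,W))$, it provides a neighbourhood of that set and a bounded set $\Phi\subset V$ with the following property. If a segment $r\mapsto u(r\theta)g\Gamma$ spends a proportion greater than $\eps$ of its time in the neighbourhood, then for some $\gamma\in\Gamma$ we have $u(r\theta)g\gamma p_H\in\Phi$ along the whole segment. After replacing $g_i$ by $g_i\gamma_i$, we may thus assume that $u(r\theta)g_ip_H$ is uniformly bounded for $|r|\le N_i$.

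Let $\Gamma_H$ be the stabilizer of $p_H$ in $\Gamma$, and let $F$ be the identity component of its Zariski closure. Then $F$ is a proper $\Q$-subgroup of $\SL_n$. Since $\Gamma_H\supset H\cap\Gamma$, the Borel density theorem shows that $F$ contains a conjugate of $W$.

We claim that some obstruction $\omega$ has a finite $\Gamma_H$-orbit. If $F$ preserves a proper nonzero rational subspace, take $\omega$ of type (I). If $F$ commutes with a non-scalar rational matrix, take $\omega$ of type (III). Otherwise $F$ is irreducible on $\mathbb C^n$. A connected irreducible algebraic subgroup of $\SL_n(\mathbb C)$ containing a transvection is $\SL_n$ or a symplectic group \cite[Theorem~1.4]{Katz}. So $F$ is symplectic. Its line of invariant forms is rational, and we take $\omega$ of type (II).

By tightness, for at least half of the $r\in[-N_i,N_i]$ we can write $u(r\theta)g_i=g\gamma$, with $g$ in a fixed compact set and $\gamma\in\Gamma$. Then $\gamma p_H$ lies in a fixed finite set, and hence so does $\gamma\omega$. So $u(r\theta)g_i\omega$ is uniformly bounded on half of the interval. It is a polynomial of degree at most two in $r$, so it is uniformly bounded on the whole interval.
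\end{proof}

Call an obstruction $\omega$ \emph{$R$-tangent at $(s,t)$} if
\[
\|h_t\omega\|\le R\quad\text{and}\quad\|X_\theta h_t\omega\|\le Re^{-\beta t}.
\]
Call $s$ \emph{regular} if $\phi(s)$ satisfies neither (1) nor (2) of Theorem~\ref{thm:dense}. Below, implied constants may depend on $R$ and $\phi$.

\begin{lemma}\label{lem:III}
For almost every regular $s$ and every $R$, no obstruction of type {\rm(III)} is $R$-tangent at $(s,t)$ once $t$ is large.
\end{lemma}

\begin{proof}
Fix $R\in\N$. For an integer matrix $M$ write
\[
h_tMh_t^{-1}=\begin{pmatrix}\lambda&\rho_t\\w_t&M'\end{pmatrix}.
\]
Here $\lambda\in\R$ and $M'$ do not depend on $t$, while $\rho_t=e^{nt}\rho_0$ and $w_t=e^{-nt}w_0$. Suppose $M$ is $R$-tangent at $(s,t)$. Computing the commutator with $X_\theta$ gives
\[
|w_t|+|\theta M'-\lambda\theta|\ll e^{-\beta t}.
\]
Let $m\ge0$ be the least integer with $|w_m|\le1$. Then $m\le t-\beta t/n+O(1)$. So for large $t$ the matrix $\tilde M=h_mMh_m^{-1}$ is bounded, and $|\rho_m|\ll e^{-\beta t}$.

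Suppose that this happens at a regular $s$ for a sequence $t\to\infty$. Assume first that $m$ is bounded along a subsequence. Then a single $M$ occurs infinitely often, and it has $\rho_0=0$. Thus $(1,\phi(s))M=\lambda(1,\phi(s))$. Let $P$ be the minimal polynomial of $\lambda$ over $\Q$, of degree $l$. The coordinates of $(1,\phi(s))$ are independent over $\Q$, so $P(M)=0$. Hence $l\ge2$, and the left $\lambda$-eigenspace has dimension $n/l$. This contradicts regularity.

So $m\to\infty$, and $s\in B_m$ for infinitely many $m$. Here $B_m$ is the set of $s$ for which some non-scalar integer matrix $M$ satisfies, with suitable fixed constants,
\begin{equation}\label{eq:Bm}
\|\tilde M\|\ll1,\qquad|w_m|\ge e^{-n},\qquad|\rho_m|+|\theta M'-\lambda\theta|\ll e^{-\beta m}.
\end{equation}

Put $\eps=\beta/(20n)$. Let $G_m$ be the set of $s$ for which there is no nonzero integer matrix $M_0$ such that $h_mM_0h_m^{-1}$ has norm at most $e^{\eps m}$ and top row of norm at most $e^{-\beta m/4}$. A regular $s$ lies in $G_m$ for all large $m$. Otherwise, applying such a matrix to a suitable short basis vector gives a nonzero vector of $h_m\Z^n$ with length at most $e^{2\eps m}$ and first coordinate at most $e^{-4n\eps m}$. Its image under $a_{4\eps m}$ has length $O(e^{-2\eps m})$, contrary to \eqref{eq:notVWA}.

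By the Borel--Cantelli lemma, it remains to prove that
\begin{equation}\label{eq:BC}
|B_m\cap G_m|\ll e^{-\eps m/3}.
\end{equation}

Let $m$ be large, let $s\in B_m\cap G_m$, and let $M$ be as in \eqref{eq:Bm}. The eigenvalues of $M$ are bounded, so its minimal polynomial $P$ lies in a fixed finite set. For every fixed polynomial $P_1$, \eqref{eq:Bm} gives
\begin{align*}
e_0^*P_1(\tilde M)&=P_1(\lambda)e_0^*+O(e^{-\beta m}),\\
\theta^*P_1(\tilde M)&=P_1(\lambda)\theta^*+P_1'(\lambda)(\theta w_m)e_0^*+O(e^{-\beta m}).
\end{align*}
In particular $P(\lambda)\ll e^{-\beta m}$. If $P$ were reducible, a proper monic factor $P_1$ would satisfy $P_1(\lambda)\ll e^{-\beta m/2}$. Then $P_1(M)\neq0$ would contradict $s\in G_m$. So $P$ is irreducible, and $\lambda=\lambda_0+O(e^{-\beta m})$ for a simple root $\lambda_0$ of $P$. The second identity, with $P_1=P$, now gives $\theta w_m\ll e^{-\beta m}$. Therefore
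\begin{equation}\label{eq:eigen}
|e_0^*(\tilde M-\lambda_0)|+|\theta^*(\tilde M-\lambda_0)|\ll e^{-\beta m}.
\end{equation}

Let $s'=s+re^{-nm}$, with $|r|\le e^{\eps m/3}$, be another point of $B_m\cap G_m$. Suppose that its matrix $M_1$ gives the same $\lambda_0$. By \eqref{eq:straight}, $h_m(s')=u(y)h_m(s)$ with $y=r\theta+O(e^{-\beta m})$. The matrix
\[
h_m(s')(M-\lambda_0)h_m(s')^{-1}=u(y)(\tilde M-\lambda_0)u(-y)
\]
has norm $O(e^{2\eps m/3})$. By \eqref{eq:eigen}, its top row is $O(e^{2\eps m/3-\beta m})$. The same bounds hold for $M_1$ at $s'$. Subtracting, and using $s'\in G_m$, we get $M=M_1$.

Hence the lower right block $M'-w_my$ of $u(y)\tilde Mu(-y)$ is bounded. Since $|w_m|\ge e^{-n}$, this forces $|r|\ll1$. There are finitely many possible $\lambda_0$. So $B_m\cap G_m$ meets every interval of length $e^{(\eps/3-n)m}$ in measure $O(e^{-nm})$, which proves \eqref{eq:BC}.
\end{proof}

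\begin{lemma}\label{lem:I}
Suppose that $\phi(s)$ is not VWA, and let $R>0$. There are arbitrarily large $t$ such that no obstruction of type {\rm(I)} is $R$-tangent at $(s,t)$.
\end{lemma}

\begin{proof}
Suppose not. For large $t$, let $\omega$ be such an obstruction, and let $L\subset\R^n$ be the subspace represented by $v=h_t\omega$. Since $X_\theta v=e_0\wedge\iota_\theta v$, the bound \eqref{eq:notVWA} gives
\[
\dist(e_0,L)\cdot\|\theta^*|_L\|\le\|X_\theta v\|/\|v\|\le e^{-\beta t+o(t)}.
\]
The element $a_\tau$ acts on $\bigwedge^r\R^n$ with eigenvalues $e^{(n-r)\tau}$ and $e^{-r\tau}$. The component of $v$ in the second eigenspace has norm $\dist(e_0,L)\|v\|$. If $\dist(e_0,L)\le e^{-\beta t/3}$, then $\|a_{-\tau}v\|\ll e^{-\tau}$ for $\tau=\beta t/(3n)$, contrary to \eqref{eq:notVWA}. So $\|\theta^*|_L\|\le e^{-\beta t/2}$. By Minkowski's theorem, for every large $t$ there is $0\ne z_t\in\Z^n$ with
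\[
\|h_tz_t\|\ll1,\qquad|\theta^*h_tz_t|\ll e^{-\beta t/2}.
\]

For an interval $Q$, let $L(Q)$ be the span of the $z_t$ with $t\in Q$. Let $t_0$ be large and $Q_0=[t_0,t_0+\beta t_0/(4n)]$. Any $n$ of the vectors $h_{t_0}z_t$, $t\in Q_0$, have determinant $O(e^{\beta t_0/4-\beta t_0/2})$. This determinant is an integer, so $L(Q_0)\ne\R^n$.

Cut $Q_0$ into $4n^2$ equal parts. If one part has a smaller span, pass to it and repeat. After at most $n$ steps we reach an interval $Q$ with $|Q|\gg t_0$, all of whose $4n^2$ parts have span $L(Q)$. Let $\omega_Q$ be a primitive integer multivector representing $L(Q)$.

If $t$ is an endpoint of $Q$, the vectors from the adjacent part give
\[
\|h_t\omega_Q\|\ll\bigl(e^{n|Q|/(4n^2)}\bigr)^n=e^{|Q|/4}.
\]
Estimate the expanding component from the right endpoint and the contracting component from the left endpoint. At the midpoint $t$ of $Q$ this gives $\|h_t\omega_Q\|\ll e^{-|Q|/4}$, contrary to \eqref{eq:notVWA}.
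\end{proof}

\subsection{Proof of Theorem~\ref{thm:dense}}
Fix a nonzero $f\ge0$ in $C_c(G/\Gamma)$ and $t_*\in\N$. Let $E$ be the set of regular $s$ such that $f(h_t(s)\Gamma)=0$ for all $t\ge t_*$. It is enough to show that $E$ is null. Otherwise, choose a density point $s\in E$ satisfying the conclusion of Lemma~\ref{lem:III}.

By \eqref{eq:straight} and the uniform continuity of $f$, the average of $f(u(r\theta)h_t\Gamma)$ over $|r|\le e^{\beta t}$ tends to $0$. Apply Proposition~\ref{prop:obs} along arbitrary sequences of times, and bound the first two coefficients of the polynomial $r\mapsto u(r\theta)h_t\omega$. We obtain $R$ such that, for every large $t$, some obstruction $\omega_t$ is $R$-tangent at $(s,t)$. It is not of type (III) when $t$ is large.

Let $c$ be a large constant. Note that $\omega_{t+c}$ is $O_c(1)$-tangent at $(s,t)$. Suppose that $\omega_t$ and $\omega_{t+c}$ are both of type (II). Their determinants are $G$-invariant, so they are bounded nonzero integers.

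If the two matrices were proportional, then $\|h_{t+c}\omega_t\|\ll1$ uniformly in $c$. As in the last proof, this would give $\|h_{t+c/2}\omega_t\|\ll e^{-c/2}$. For large $c$ this contradicts $|\det\omega_t|\ge1$. Hence
\[
M=\det(\omega_t)\,\omega_{t+c}\,\omega_t^{-1}
\]
is a non-scalar integer matrix. This expression is $G$-equivariant, and the matrix $h_t\omega_th_t^{\mathsf T}$ has bounded inverse. By the product rule, $M$ is $O_c(1)$-tangent at $(s,t)$. Lemma~\ref{lem:III} excludes this for large $t$.

So for every large $t$ one of $\omega_t$ and $\omega_{t+c}$ is of type (I). This contradicts Lemma~\ref{lem:I}. \qed

\section{Examples}\label{sec:ex}

\subsection{The curve \eqref{eq:W} is good and nonplanar}
Let $g=c_0+\sum_jc_j\phi_j$ and $c=\max_{j\ge2}|c_j|$. Let $J\subset[0,1]$ have centre $s_0$ and length $r$. We claim that
\begin{equation}\label{eq:lower}
\sup\nolimits_J|g|\gg cr^{1+\beta}.
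\end{equation}
Let $A$ be a large constant. Choose $m$ with $A\le2^mr\le2^kA$, in the residue class of an index $j\ge2$ with $|c_j|=c$. Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with integral $1$, and put $\psi(s)=\chi((s-s_0)/r)\exp(-\sqrt{-1}\,2^ms)$.

Compute $\int g\psi''$ term by term, integrating by parts twice. The resonant frequency contributes $\frac12cr2^{(1-\beta)m}$ in absolute value. The other frequencies contribute
\[
O\Bigl(c\sum_{m'}2^{(1-\beta)m'}/\max(2^m,2^{m'})\Bigr)=O(c2^{-\beta m}).
\]
For large $A$ the resonant term dominates. Since $\int|\psi''|\ll_Ar^{-1}$, we get \eqref{eq:lower}.

The oscillation of $g'$ on $J$ is $O(cr^\beta)$. So \eqref{eq:lower} gives
\[
\sup\nolimits_J|g'|\le C_0|J|^{-1}\sup\nolimits_J|g|
\]
for all $g$ and $J$, with a constant $C_0\ge1$. Shortening an interval by a proportion $1/(2C_0)$ therefore at most halves the supremum of $|g|$. Cut $J$ into $L\ge2C_0$ equal parts. On each part the supremum is at least $\kappa\sup_J|g|$, with $\kappa=\kappa(C_0,L)>0$. On one part, $|g|\ge\frac12\sup_J|g|$ throughout.

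Iterating $l$ times, we get $|g|\ge\frac12\kappa^l\sup_J|g|$ outside a proportion $(1-1/L)^l$ of $J$. This proves \eqref{eq:good}, and nonplanarity follows from \eqref{eq:lower}.

Finally, suppose that $\phi_j$, $j\ge2$, agrees with a $C^2$ function on a set with a density point $s_0$. Then $\phi_j$ minus an affine function is $O(r^2)$ on most of $J$. For small $r$ this contradicts \eqref{eq:good} and \eqref{eq:lower}.

\subsection{Proof of Theorem~\ref{thm:sharp}(1)}
We use the classical lacunary construction of singular vectors. Construct a Cantor set $K\subset[0,1]$ by removing, at step $m$, a middle interval of length $4^{-m}$ from each remaining interval. Then $|K|=1/2$. Let $\epsilon_m:K\to\{0,1\}$ record the choice of left or right at step $m$. These digits are independent and uniform for normalized Lebesgue measure on $K$.

Extend $\epsilon_m$ to a smooth function $\chi_m$ which is locally constant near $K$ and satisfies $|\chi_m^{(l)}|\ll_l4^{ml}$. Let $\psi=0$ on $K$, and let $\psi(s)=\exp(-1/((s-a)(b-s)))$ on each gap $(a,b)$. Then $\psi$ is smooth. Put $\phi_1(s)=s$ and
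\[
\phi_j=\sum_{m\equiv j\ (\mathrm{mod}\ k-1)}2^{-m!}\chi_m+\lambda\psi^j\qquad(2\le j\le k).
\]
This is a $C^\infty$ curve, and $\phi_j'=0$ on $K$ for $j\ge2$.

The Wronskian of $1,\phi_1,\dots,\phi_k$ is a polynomial in $\lambda$. Its leading coefficient is the Wronskian of $1,s,\psi^2,\dots,\psi^k$. On each gap these functions are analytic and linearly independent. By Fubini's theorem we can fix $\lambda$ so that the first Wronskian is nonzero almost everywhere off $K$.

Suppose that a nontrivial combination $c_0+\sum c_j\phi_j$ vanishes on a set of positive measure. All its derivatives vanish almost everywhere on that set. So the set lies in $K$ up to a null set, and $c_1=0$. But on $K$ the functions $\phi_2,\dots,\phi_k$ are independent random variables without atoms, a contradiction. Thus $\phi$ is nonplanar.

Let $s\in K$ and $q=2^{m!}$, and let $j\ge2$ be congruent to $m$ modulo $k-1$. Then
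\[
\dist(q\phi_j(s),\Z)\le2^{1+m!-(m+k-1)!}.
\]
For $N=q^2$ and large $m$, the right side is at most $N^{-k-1}$. So $a_{\log N}u(\phi(s))\Z^n$ has a nonzero vector of length $O(N^{-1/2})$. At least half of the mass escapes along these times, and \eqref{eq:main} fails. If $k\ge3$, the same bounds hold for all $N\in[2^{2\cdot m!},2^{2(m+1)!}]$. Then $\phi(s)$ is singular for every $s\in K$. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}(2)}
We reparametrize the curve $\gamma(y)=(y,\dots,y^k)$, $y\in[0,1]$, by a measure of Riesz product type. Fix a smooth, compactly supported, nonzero $f$ with $0\le f\le1$. Put
\[
g_t(y)=\frac{1+f(a_tu(\gamma(y))x)}{1+\mu_G(f)}.
\]
Then $\frac12\le g_t\le2$ and $|g_t'|\ll e^{nt}$. By Theorem~\ref{thm:gen}, $g_t\to1$ and $g_t^2\to c$ weak-$*$ in $L^\infty$, where $c>1$ is a constant.

We choose $t_0=0$ and $t_{j+1}\ge t_j+1$ inductively. Write $\delta_j=e^{-nt_j}$, $P_j=g_{t_1}\cdots g_{t_j}$ and $F_j(y)=\int_0^yP_j$. By weak-$*$ convergence, we can take $t_{j+1}$ so large that
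\[
\|F_{j+1}-F_j\|_\infty\le8^{-j-1}\delta_j,\qquad\Bigl|\int_0^1(g_{t_{j+1}}^2-c)P_j\Bigr|\le2^{-j}.
\]
Then $F_j$ converges to a function $F$ with $\|F-F_j\|_\infty\le8^{-j}\delta_j/7$. Let $\nu=dF$.

Since $P_j\ge2^{-j}$, we have $\nu(Q)\asymp\int_QP_j$ for all intervals $Q$ with $|Q|\ge\delta_j$. On an interval of length $2\delta_{j-1}$, the function $P_j$ varies by a bounded factor. Hence adjacent intervals of equal length have comparable positive $\nu$-measure. It follows that $F$ is strictly increasing, and that for some $\sigma>0$
\[
\nu(Q')\ll(|Q'|/|Q|)^\sigma\nu(Q)\qquad\text{for all intervals }Q'\subset Q.
\]

Let $\phi=\gamma\circ F^{-1}$ on $[0,F(1)]$. This curve is nonplanar. It is differentiable almost everywhere, because $F^{-1}$ is monotone. For a polynomial $P$ of degree at most $k$, the set $\{y\in Q:|P(y)|<\eps\sup_Q|P|\}$ consists of $O(1)$ intervals of length $O(\eps^{1/k}|Q|)$. So $\phi$ is good.

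Finally, integration by parts gives
\[
\int g_{t_j}\,d\nu=\int_0^1g_{t_j}^2P_{j-1}+O(8^{-j})\longrightarrow cF(1).
\]
If \eqref{eq:main} held, the limit would be $F(1)$. \qed

\end{document}
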